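# Self-avoiding walk on transitive graphs: locality of the connective constant and ballisticity under nonamenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_n$ count the $n$-step self-avoiding walks from a vertex of an infinite transitive graph of degree at least 3, and let $\mu$ be the connective constant. We prove that $c_n\le\mu^{n+C\sqrt n}$ with an absolute constant $C$. This proves Benjamini's conjecture that $\mu$ is continuous under local convergence. It also shows that $\mu$ is computable for every Cayley graph of a group with solvable word problem. We then prove the conjecture that on every nonamenable transitive graph, self-avoiding walk is ballistic and $c_n\asymp\mu^n$.

## 1. Introduction

Throughout, $G$ is an infinite, connected, simple, vertex-transitive graph of finite degree $d\ge3$. The degree condition excludes only $\mathbb Z$. Fix a vertex $o$, and let $V(r)$ be the number of vertices in a ball of radius $r$. Let $c_n$ be the number of $n$-step self-avoiding walks from $o$. The connective constant is $\mu=\lim c_n^{1/n}=\inf c_n^{1/n}$.

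Lindorfer and Woess [LW] showed that $\mu$ is algebraic when all ends of $G$ have size at most 2, by describing the walks with a context-free grammar. Lehner and Lindorfer [LL] extended algebraicity to graphs whose ends are all thin. These methods rely on finite cut sets and do not apply to one-ended graphs. They leave two general questions. Can $\mu$ always be approximated from a finite part of the graph? Does the walk behave as on a tree whenever the graph is nonamenable? We answer both.

### 1.1 Results

**Theorem A.** There is an absolute constant $C$ such that, for every $G$ and every $n\ge1$,
$$\mu^n\le c_n\le \mu^{\,n+C\sqrt n}.$$

**Corollary B (locality).** If the rooted balls of radius $R\ge1$ in $G$ and $G'$ are isomorphic, then
$$|\log\mu(G)-\log\mu(G')|\le \frac{C\log d}{\sqrt R}.$$
In particular, $\mu$ is continuous under local convergence of infinite transitive graphs. Moreover, every Cayley graph of an infinite finitely generated group with solvable word problem has a computable connective constant.

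*Proof.* The ball of radius $R$ determines $c_R$, and Theorem A gives $0\le R^{-1}\log c_R-\log\mu\le CR^{-1/2}\log d$. ∎

**Theorem C.** If $\log V(r)/\log r\to\infty$, then $c_n\le\mu^n\exp(n^{o(1)})$. If $G$ has exponential growth, then $c_n\le\mu^n\exp(C_G\log^2n)$ for $n\ge2$.

Let $\Omega_n(x,y)$ count the $n$-step self-avoiding walks from $x$ to $y$. Write $\|\cdot\|$ for the operator norm on $\ell^2$ of the vertex set.

**Theorem D.** If $G$ is nonamenable, there are $a,C>0$, depending on $G$, such that the following hold for all $n,x,y$.

1. $\|\Omega_n\|\le Ce^{-an}\mu^n$.
2. $\mu^n\le c_n\le C\mu^n$.
3. A uniform $n$-step self-avoiding walk ends within distance $an$ of its start with probability at most $Ce^{-an}$.
4. The critical two-point function satisfies $\sum_m\Omega_m(x,y)\mu^{-m}\le Ce^{-a\operatorname{dist}(x,y)}$.
5. The number of $n$-step self-avoiding polygons through $o$ is at most $Ce^{-an}\mu^n$.

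### 1.2 Previous results

Hammersley and Welsh [HW] proved $c_n\le\mu^ne^{O(\sqrt n)}$ on hypercubic lattices, where sharper bounds are now known [K, HS, Lu].

The locality conjecture is due to Benjamini [B1]; see also [SXZ, Conjecture 1.1]. Grimmett and Li [GL2] proved it for graphs with unimodular graph height functions whose parameters are uniformly bounded. Lindorfer [L] removed unimodularity from the underlying bridge theorem. Height functions need not exist: the standard Cayley graphs of the Grigorchuk and Higman groups have none [GL3]. To our knowledge, nothing better than $c_n\le\mu^{n+o(n)}$ was known for general transitive graphs.

Ballisticity on nonamenable graphs is conjectured in [DH, B2], and parts 2–4 of Theorem D are conjectured in [H1]. These conclusions, or some of them, were known in the following cases:

- hyperbolic planar tessellations (Madras and Wu [MW], Benjamini [B2], Panagiotis [P]);
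- nonamenable graphs with small spectral radius or large girth (Nachmias and Peres [NP]);
- graphs with a nonunimodular transitive group of automorphisms (Hutchcroft [H1]);
- transitive graphs with infinitely many ends (Lehner, Lindorfer and Panagiotis [LLP]).

### 1.3 Method, inputs and notation

The first new idea replaces height functions by volume growth. We cut any walk into a few pieces, each having a large tree attached at both ends. Random branches of these trees then join independent pieces without collisions. This handles fast growth. Slow growth is handled by structure theory and the Hammersley–Welsh method. Such a division by growth is familiar from percolation [EH].

The second new idea is a bootstrap. We measure how much entropy a random path must lose in order to make the norm of its endpoint kernel small. If part 1 of Theorem D fails, this cost can always be lowered by a fixed amount. But Theorem C shows that it cannot be negative.

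Besides textbook facts (see [LP]), we use three published results:

- the structure theorem of Tessera and Tointon [TT], stated in §4;
- Hutchcroft's theorem for nonunimodular graphs [H1], stated in §5.4;
- the bound $\mu\ge\sqrt{d-1}$ of Grimmett and Li [GL1], which gives $2\le\mu^2$ and $d\le\mu^4$.

The first is ineffective, so we obtain no numerical value for the constant in Theorem A.

A *path* is a finite oriented self-avoiding walk, possibly of length 0. A path $\gamma$ has length $|\gamma|$, first vertex $\gamma^-$ and last vertex $\gamma^+$. Intersections refer to vertex sets. *Invariant* means invariant under $\Gamma=\operatorname{Aut}(G)$. We set
$$z=1/\mu,\qquad c_n=\mu^{n+E(n)},\qquad s(n)=\sup_{j\ge n}E(j)/j .$$
Then $0\le s(n)\le3$, and $s(n)$ decreases to 0.

## 2. Cutting

Call a path $\gamma$ of positive length **$(K,L)$-open** if there are disjoint trees $U^-,U^+$ in $G$ such that $U^\pm\cap\gamma=\{\gamma^\pm\}$, and $U^\pm$ has exactly $K$ vertices and depth at most $L$ when rooted at $\gamma^\pm$.

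**Lemma 2.1.** Let $r,K\ge1$ be integers with $V(r)\ge68rK^2$. Every path $\omega$ with $1\le|\omega|<K$ is a concatenation of at most $8r+1$ paths that are $(K,10r)$-open. One of these starts within distance $2r$ of $\omega^-$ and ends within distance $2r$ of $\omega^+$.

*Proof.* We use two facts about trees.

(a) *Every vertex is the root of two trees in $G$ that share only the root, have depth at most $2r$, and have at least $V(r)/4$ vertices each.*

Take a breadth-first spanning tree of a ball of radius $r$. It has a vertex $v$ whose removal leaves components of size at most $V(r)/2$. Collect these components in decreasing order of size until their total first reaches $V(r)/4$. The total is then at most $V(r)/2$. The collected components together with $v$ form one tree, and the remaining components together with $v$ form the other. Now use transitivity.

(b) *Let $T$ be a rooted tree and $Y$ a vertex set containing its root. If $T$ has at least $j|Y|$ vertices, it has a subtree with exactly $j$ vertices whose top vertex is in $Y$ and whose other vertices are outside $Y$.*

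Here the top vertex is the one nearest the root. To prove (b), group the vertices by their nearest ancestor in $Y$, counting a vertex as its own ancestor. Take the largest group and delete leaves as needed.

By (a), take trees $T_1,T_2$ rooted at $\omega^-$ and $T_3,T_4$ rooted at $\omega^+$, each with at least $17rK^2$ vertices. We apply (b) in three rounds.

1. For $i=1,2$, apply it to $T_i$ with $Y=\omega$. This gives $T_i'$ with $(4r+2)K$ vertices and top vertex $y_i$.
2. Let $Y$ consist of $\omega$, $T_1'$, $T_2'$ and the tree paths from $\omega^-$ to $y_1,y_2$. Then $|Y|\le17rK$. For $i=3,4$, obtain $U_i\subset T_i$ with $K$ vertices and top vertex $x_i$. Let $X'$ be the path from $x_3$ through $\omega^+$ to $x_4$ in $T_3\cup T_4$. It has length at most $4r$.
3. For $i=1,2$, apply (b) to $T_i'$ with $Y=X'\cup\{y_i\}$. This gives $U_i$ with $K$ vertices and top vertex $x_i$. Let $X$ be the path from $x_1$ through $\omega^-$ to $x_2$ in $T_1\cup T_2$. It too has length at most $4r$.

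By construction, the four sets $U_i\setminus\{x_i\}$ are pairwise disjoint and avoid $\omega\cup X\cup X'$.

Cut $\omega$ at every visit to $X\cup X'$. There are at most $8r+1$ pieces. The first piece that ends on $X'$ starts on $X$, which gives the last assertion of the lemma.

Each piece $\gamma$ meets $X\cup X'$ exactly in its two ends. In the graph $X\cup X'$, no single vertex $v$ separates $\{\gamma^-,\gamma^+\}$ from $\{x_1,\dots,x_4\}$. Indeed, one end of $\gamma$ differs from $v$. That end lies on $X$ or $X'$, and one of the two directions from it along that path avoids $v$.

By Menger's theorem, $X\cup X'$ therefore contains disjoint paths from $\gamma^-$ and $\gamma^+$ to some $x_i$ and $x_j$. They have length at most $8r$. Attach $U_i$ and $U_j$ to them, and delete leaves until each tree has $K$ vertices. This shows that $\gamma$ is $(K,10r)$-open. ∎

## 3. Gluing

In this section $G$ is unimodular. This means that the mass-transport principle holds: the row sums and column sums of an invariant kernel $F(x,y)\ge0$ have a common value $\Sigma(F)$. By the Schur test, $F(x,y)\le\|F\|\le\Sigma(F)$.

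We consider finite objects, such as paths decorated with trees, each with an equivariantly chosen base vertex. A **law** is an invariant nonnegative weight on such objects for which the objects based at $o$ have total weight 1. Mass transport gives two facts.

- *Re-rooting.* Being a law, and the expectation of any invariant quantity, do not depend on the choice of base vertex.
- If each object equivariantly determines a set of at most $N$ vertices, then the objects whose set contains a given vertex have total weight at most $N$.

A **link** is a path $\pi$ with a decomposition $\pi=\alpha\gamma\beta$. The *core* $\gamma$ has positive length, and $\alpha,\beta$ are the *tails*. A law $w$ on links defines the kernels
$$Q(x,y)=w(\pi^-=x,\ \pi^+=y),$$
$$I(x,y)=w(\pi^-=x,\ y\in\pi),\qquad O(y,x)=w(y\in\pi,\ \pi^+=x),$$
$$I'(x,y)=w(\pi^-=x,\ y\in\gamma\beta),\qquad O'(y,x)=w(y\in\alpha\gamma,\ \pi^+=x).$$
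We have $\Sigma(Q)=1$ and $Q\le I'$. If links have at most $N$ vertices, then $\Sigma(I),\Sigma(O)\le N$. Call the law **$\varepsilon$-spread** if all entries of $I'$ and $O'$ are at most $\varepsilon$.

Given link laws $w_1,\dots,w_k$, form a random **chain** $\pi_1,\dots,\pi_k$ from $o$ by sampling each $\pi_i$ from $w_i$ among the links that start where the previous link ends. For $i<j$, transporting mass from $\pi_i^-$ to each point of $\pi_i\cap\pi_j$ gives
$$\mathbb E\,\#(\pi_i\cap\pi_j)=(O_iQ_{i+1}\cdots Q_{j-1}I_j)(o,o).\tag{3.1}$$
The same formula holds with $\alpha_i\gamma_i$ and $O_i'$ in place of $\pi_i$ and $O_i$, or with $\gamma_j\beta_j$ and $I_j'$ in place of $\pi_j$ and $I_j$.

A chain is **clean** if nonconsecutive links are disjoint and, for all $i<k$,
$$\alpha_i\gamma_i\cap\pi_{i+1}=\varnothing=\pi_i\cap\gamma_{i+1}\beta_{i+1}.$$
In a clean chain, different links can meet only within a pair of tails $\beta_i,\alpha_{i+1}$. Let $\sigma_i$ be the loop-erasure of $\beta_i\alpha_{i+1}$. Then
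$$\eta=\alpha_1\gamma_1\sigma_1\gamma_2\cdots\sigma_{k-1}\gamma_k\beta_k\tag{3.2}$$
is self-avoiding and has the same endpoints as the chain.

**Lemma 3.1.** Let $\mathcal A$ be an invariant set of paths of length $m\ge1$, of which $a$ start at $o$. Suppose that an $\varepsilon$-spread link law has tails of length at most $L$ and core uniform on $\mathcal A$, so that each core has weight $1/a$. Put $N=m+2L+1$. If $k^2N^2\varepsilon\le1$, then
$$a^k\le2(2L+1)^k\max\{c_j:\ km\le j\le k(m+2L)\}.$$

*Proof.* Take a chain of $k$ such links. By (3.1), a consecutive pair violates cleanness with probability at most $2N\varepsilon\le N^2\varepsilon$. Entries of positive powers of $Q$ are at most $\varepsilon$, so a nonconsecutive pair meets with probability at most $N^2\varepsilon$. Hence the chain is clean with probability at least $1/2$.

Each sequence of cores has probability at most $a^{-k}$, so at least $a^k/2$ sequences occur in clean chains. Such a sequence is determined by the path $\alpha_1\gamma_1\sigma_1\cdots\gamma_k$ and the $k$ lengths $|\alpha_1|,|\sigma_1|,\dots,|\sigma_{k-1}|$. Each of these lengths lies in $[0,2L]$. ∎

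**Tree links.** Start from any law on $(K,L)$-open paths of length at most $m$. Given $\gamma$, choose a valid pair $(U^-,U^+)$ uniformly. Then choose $p\in U^-$ and $q\in U^+$ uniformly and independently. Let $\alpha$ be the tree path from $p$ to $\gamma^-$, and $\beta$ the tree path from $\gamma^+$ to $q$.

This link law is $(N/K)$-spread, where $N=m+2L+1$. Indeed, the tuples $(\gamma,U^-,U^+,q)$ with $y\in\gamma\beta$ have total weight at most $N$. Given such a tuple, $p=x$ has probability at most $1/K$. The bound on $O'$ is symmetric.

**Proposition 3.2.** If $G$ is unimodular and $V(r)\ge(12n)^{11}$, then
$$E(n)\le1000\,r^2+n\,s(2n).$$

*Proof.* Since $E(n)\le3n$, we may assume $r\le n$. Put $K=(9n)^5$, $L=10r$ and $k=2n$. Then $68rK^2\le(12n)^{11}$, so Lemma 2.1 applies to paths of length $n$.

For $m\le n$, let $a_m$ count the $(K,L)$-open paths of length $m$ from $o$. Here $N\le22n$ and $k^2N^3\le K$, so Lemma 3.1 applies to tree links. It gives
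$$a_m\le2(20r+1)\,\mu^{(m+20r)(1+s(2n))}\le\mu^{m(1+s(2n))+92r}.$$

There are at most $n^{8r}$ ways to choose the cut times in Lemma 2.1, and there are at most $9r$ pieces. Also $n\le\mu^r$, because $n^{11}\le V(r)\le d^{2r}\le\mu^{8r}$. Therefore
$$c_n\le\mu^{8r^2}\,\mu^{n(1+s(2n))+828r^2}.\qquad∎$$

Let $r(n)$ be the least $r$ with $V(r)\ge(12n)^{11}$. Suppose that, for $n\ge n_0$, the function $\varphi(n)$ is nonincreasing and at least $1000\,r(n)^2/n$. Proposition 3.2 then gives $s(n)\le\varphi(n)+s(2n)$. Since $s(n)\to0$, iteration yields
$$E(n)\le n\sum_{i\ge0}\varphi(2^in)\qquad(n\ge n_0).\tag{3.3}$$

**Proof of Theorem C for unimodular $G$.** Under superpolynomial growth, take $\varphi(n)=n^{\epsilon-1}$ in (3.3), for any $\epsilon\in(0,1)$. Under exponential growth, take $\varphi(n)=C_G(\log n)^2/n$. ∎

The nonunimodular case is covered in §5.4.

## 4. Height functions and the proof of Theorem A

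Let $A$ be a positive integer. An **$A$-height function** is a real function $h$ on the vertices with three properties:

- $|h(x)-h(y)|\le A$ whenever $x$ and $y$ are adjacent;
- every $x$ has a neighbour of height at least $h(x)+1$ and a neighbour of height at most $h(x)-1$;
- some group $\Lambda\le\Gamma$ with at most $A$ vertex orbits preserves all height differences.

The next proposition adapts the Hammersley–Welsh argument, as in [GL2, L], to real heights. We prove it because its constant must not depend on $d$.

**Proposition 4.1.** If $G$ has an $A$-height function, then $E(n)\le C_A\sqrt n$, where $C_A$ depends only on $A$.

*Proof.* Put $H=\lfloor h\rfloor$ and $L=2(A^2+1)+A$. A path $\gamma$ is an *ascent of span $a$* if $H(\gamma^+)-H(\gamma^-)=a$ and $H(\gamma^-)\le H\le H(\gamma^+)$ along $\gamma$. Descents are defined symmetrically. Let $\mathcal B$ be the set of ascents, or the set of descents, with given start $x$ and given span $a$. We claim that
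$$\sum_{\gamma\in\mathcal B}z^{|\gamma|}\le\mu^L.\tag{4.1}$$
We treat ascents. For descents, exchange up and down.

Given a vertex $y$, take $A^2+1$ steps from $y$, each gaining height at least 1, to reach $y'$. Similarly descend $A^2+1$ steps from $x$ to $x'$. A path of length less than $A$ joins $y'$ to $gx'$ for some $g=g_y\in\Lambda$, and $h$ varies by at most $A^2$ along it. Loop-erasing the resulting walk $y\to y'\to gx'\to gx$ gives a path $\sigma_y$ of length at most $L$. We have $h(gx)\ge h(y)+2$, and the interior vertices of $\sigma_y$ have heights in $[h(y)+1,\,h(gx)-1]$. Fix these choices for every $y$.

Given $\gamma_1,\dots,\gamma_k\in\mathcal B$, follow $\gamma_1$ to its end $y$, then $\sigma_y$, then $g_y\gamma_2$, and so on, finishing with a path $\sigma$. Heights on an ascent $\gamma$ lie strictly between $h(\gamma^-)-1$ and $h(\gamma^+)+1$, and $\Lambda$ preserves this property. Hence the result is self-avoiding.

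The result also determines $\gamma_1,\dots,\gamma_k$. Indeed, $\gamma_1$ is its longest initial segment on which $H\le H(x)+a$. This determines $\sigma_y$ and $g_y$, so we can apply $g_y^{-1}$ to the rest and repeat. For $0<\zeta<z$ and all $k$, it follows that
$$\Big(\zeta^L\sum_{\gamma\in\mathcal B}\zeta^{|\gamma|}\Big)^k\le\sum_jc_j\zeta^j<\infty.$$
Letting $k\to\infty$ and then $\zeta\uparrow z$ proves (4.1).

Now take a path of length $n$. Starting at its last minimum of $H$, cut at the last maximum of the remainder, then at the last minimum of the new remainder, and so on. This gives alternating ascents and descents with strictly decreasing positive spans, whose sum is at most $An$. Do the same backwards from the first minimum. Finally, cut the part between the first and last minima at a maximum of that part. This gives an ascent and a descent with a common span in $[0,An]$.

A set of distinct positive integers with sum at most $m$ has at most $\sqrt{2m}$ elements. The number of such sets is at most
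$$\inf_{\theta>0}e^{\theta m}\prod_{j\ge1}(1+e^{-\theta j})\le\inf_{\theta>0}e^{\theta m+1/\theta}=e^{2\sqrt m}.$$
Summing over the spans and using (4.1) for each piece,
$$c_nz^n\le(An+1)\,e^{4\sqrt{An}}\,\mu^{L(2\sqrt{2An}+2)}.$$
Since $\mu\ge\sqrt2$, the proposition follows. ∎

We use the following special case of [TT, Corollary 2.4], a finitary form of the theorems of Gromov and Trofimov that builds on work of Breuillard, Green and Tao.

> There are absolute constants $r_0$ and $M$ with the following property. If $V(r)\le r^{45}$ for some $r\ge r_0$, then $\Gamma$ has a normal subgroup $\Gamma_0$ with finite orbits such that $\Gamma/\Gamma_0$ is finitely generated, acts on the set of $\Gamma_0$-orbits with finite stabilizers, and has a nilpotent normal subgroup of index at most $M$.

We may take $r_0$ and $M$ to be integers, with $r_0\ge12^{11}$.

**Lemma 4.2.** If $G$ is nonunimodular, or if $V(r)\le r^{45}$ for some $r\ge r_0$, then $G$ has an $8M^5$-height function.

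*Proof.* Suppose first that $G$ is nonunimodular. The modular function $\Delta(x,y)=|\Gamma_yx|/|\Gamma_xy|$ is invariant, is not identically 1, and satisfies $\Delta(x,y)\Delta(y,v)=\Delta(x,v)$. Scale $\log\Delta(o,\cdot)$ so that its largest increment along an edge is 1. By transitivity, every vertex is both the start and the end of an edge with increment 1. This gives a 1-height function.

In the second case, the nilpotent subgroup is infinite and finitely generated, so it maps onto $\mathbb Z$. Pulling back gives a normal subgroup $\Lambda$ of $\Gamma$, of index at most $M$, and a surjective homomorphism $\psi:\Lambda\to\mathbb Z$. It vanishes on vertex stabilizers, since these have finite image in $\Gamma/\Gamma_0$.

Choose a tree $Y$ in $G$ containing exactly one vertex of each $\Lambda$-orbit. Define $f_0(gy)=\psi(g)$ for $g\in\Lambda$ and $y\in Y$. Its gradient $\nabla f_0$ on directed edges is $\Lambda$-invariant and not identically zero. Let $e_0$ maximize $|\nabla f_0|$. Let $\mathcal D$ be the set of $\Lambda$-orbits of directed edges obtained from $e_0$ and the edges of $Y$ by applying $\Gamma$ and reversal. Then $|\mathcal D|\le2M^2$.

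Among the functions $f=f_0+u$ with $u$ invariant under $\Lambda$, choose one minimizing $\sum_{e\in\mathcal D}\nabla f(e)^2$. Differentiating in $u$ shows that $f$ is *balanced*: for each vertex orbit, $\nabla f$ sums to zero over the members of $\mathcal D$ that start in that orbit.

Let $b=\max_{\mathcal D}|\nabla f|$. Since $f=u$ on $Y$, the oscillation of $u$ is at most $(M-1)b$. Hence $|\nabla f_0(e_0)|\le Mb$. It follows that $b>0$ and that $|\nabla f|\le2Mb$ on all edges. Rescale so that $b=1$.

Let $g_i$ run over coset representatives of $\Lambda$ in $\Gamma$. By normality, each $f\circ g_i$ is balanced and has $\Lambda$-invariant gradient. By transitivity, at every vertex some $f\circ g_i$ has increment $\pm1$ along an outgoing edge whose orbit is in $\mathcal D$.

Put $h=\sum_it_i\,f\circ g_i$, with the $t_i$ independent and uniform on $[-1,1]$. Then $|\nabla h|\le2M^2$. For each vertex orbit, with probability at least $1-1/(2M)$, some member of $\mathcal D$ starting there has $|\nabla h|\ge1/(2M)$. Fix $(t_i)$ for which this holds at all orbits. By balance, each orbit also has an increment of the opposite sign and of size at least $1/(4M^3)$. Thus $4M^3h$ is an $8M^5$-height function. ∎

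**Proof of Theorem A.** In the cases covered by Lemma 4.2, apply Proposition 4.1. Otherwise $G$ is unimodular and $V(r)>r^{45}$ for all $r\ge r_0$. For $n\ge r_0^4$, the radius $r=\lceil n^{1/4}\rceil$ then satisfies $V(r)\ge12^{11}r^{44}\ge(12n)^{11}$. So (3.3) applies with $\varphi(n)=4000/\sqrt n$ and gives $E(n)\le14000\sqrt n$. For $n<r_0^4$, we have $E(n)\le3n\le3r_0^2\sqrt n$. ∎

## 5. Nonamenable graphs

In §§5.1–5.3, $G$ is unimodular and nonamenable, and constants depend only on $G$. The simple random walk operator $P$ has norm $\rho<1$, and $G$ has exponential growth. By the unimodular case of Theorem C,
$$S(T):=\sum_{m\le T}c_mz^m\le\exp(C\log^2T)\qquad(T\ge2).\tag{5.1}$$

For an invariant set $\mathcal A$ of paths, let $\mathcal A_m(x,y)$ count its members of length $m$ from $x$ to $y$. Define
$$Z(\mathcal A)=\sum_mz^m\,\Sigma(\mathcal A_m),\qquad Z_2(\mathcal A)=\sum_mz^m\|\mathcal A_m\|\le Z(\mathcal A).$$
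Write $\mathcal A\mathcal B$ for the set of paths consisting of a member of $\mathcal A$ followed by a member of $\mathcal B$. Both $Z$ and $Z_2$ are monotone, subadditive under unions, and submultiplicative under this product.

### 5.1 Exposed paths

Put $\delta=(1-\rho)^2/2$. For a finite set $Y$ and $x\in Y$, let $q_Y(x)$ be the probability that simple random walk from $x$ never returns to $Y$. Call $x$ **exposed in $Y$** if $q_Y(x)\ge\delta$. An exposed vertex remains exposed in every subset that contains it.

**Lemma 5.1.** At least $\delta|Y|$ vertices of $Y$ are exposed in $Y$.

*Proof.* Extend $q_Y$ by zero. Decomposing at the last visit to $Y$ shows that $(1-P)^{-1}q_Y=1$ on $Y$. Hence $|Y|\le(1-\rho)^{-1}|Y|^{1/2}\|q_Y\|_2$, and so $\sum q_Y\ge\|q_Y\|_2^2\ge2\delta|Y|$. The unexposed vertices contribute at most $\delta|Y|$ to this sum. ∎

Fix an integer $D\ge1$ with $\sum_{j\ge D}(j+1)\rho^j\le\delta^2/2$. Independent random walks started at distance at least $D$ then have intersecting traces with probability at most $\delta^2/2$.

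Call a path **exposed** if both ends are exposed in it, and **wide** if its ends are at distance at least $D$. Paths of length 0 are exposed. Put $m_0=\lceil4V(D)/\delta\rceil$. Counting vertices gives the following fact.

**(∗)** If a path has length at least $m_0$, any set containing a proportion $\delta/2$ of its vertices includes one at distance more than $D$ from both ends.

**Walk links.** Start from any law on wide exposed paths of length at most $m$. Given $\gamma$, run independent $\ell$-step random walks from its ends, conditioned not to return to $\gamma$ and to have disjoint traces. Use their loop-erasures as the tails, reversing the first.

The conditioning event has probability at least $\delta^2/2$, so it multiplies weights by at most $2\delta^{-2}$. Each entry of $P^\ell$ is at most $\rho^\ell$. With $N=m+2\ell+1$, the argument used for tree links shows that this law is $2\delta^{-2}N\rho^\ell$-spread. Also, its kernel $Q$ is entrywise at most $2\delta^{-2}P^\ell FP^\ell$, where $F$ is the endpoint kernel of the core. Hence
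$$\|Q\|\le2\delta^{-2}\rho^{2\ell}.\tag{5.2}$$

**Lemma 5.2.** Let $\mathcal E(n)$ be the set of exposed paths of length at most $n$. There is $C_0>0$ such that $Z(\mathcal E(n))\le n^{C_0}$ for all $n\ge2$.

*Proof.* Let $a$ count the wide exposed paths of length $m\ge2$ from $o$. Apply Lemma 3.1 to walk links, with $k=m$ and $L=\ell=\lceil C\log m\rceil$ for a large constant $C$. By (5.1),
$$az^m\le2(2\ell+1)\,\mu^{2\ell}\,S(mN)^{1/m}\le m^{O(1)}.$$
By Lemma 5.1 and (∗), every exposed path of length at least $m_0$ is a concatenation of two wide exposed paths. The lemma follows. ∎

### 5.2 A supply of pieces

Suppose, for a contradiction, that
$$\|\Omega_m\|\ge\mu^m\quad\text{for all }m.\tag{5.3}$$

Let $J\ge0$ be an invariant kernel, and let $\theta>0$ satisfy $\|J\|\le\theta$. Call $x\in Y$ **usable in $Y$** if it is exposed in $Y$ and $(J1_Y)(x)\le2\theta/\delta$. Usability passes to subsets. Since $\langle1_Y,J1_Y\rangle\le\theta|Y|$, Lemma 5.1 shows that at least $\delta|Y|/2$ vertices of $Y$ are usable.

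Let $\mathcal U(n)$ be the set of wide paths of length at most $n$ in which both ends are usable.

**Lemma 5.3.** Assume (5.3). Then $Z_2(\mathcal U(n))\ge2n^{1/5}$ for all $n\ge n_1$, where $n_1$ does not depend on $J$ or $\theta$.

*Proof.* We use differential inequalities for operator norms, in the spirit of [H2]. Let $\mathcal H$ be the set of paths whose first vertex is usable, and $\mathcal B$ the set of paths with both ends usable. For $0<y<1$, put
$$f(y)=\sum_m\|\Omega_m\|(zy)^m,\quad h(y)=\sum_m\|\mathcal H_m\|(zy)^m,\quad b(y)=\sum_m\|\mathcal B_m\|(zy)^m.$$

A path of length $m$ can be cut at a usable vertex in at least $\delta(m+1)/2$ ways. So, entrywise and with sums over $i+j=m$,
$$\tfrac\delta2(m+1)\Omega_m\le\sum\mathcal H_i^{\mathsf T}\mathcal H_j,\qquad
\tfrac\delta2(m+1)\mathcal H_m\le\sum\mathcal B_i\mathcal H_j,\qquad
\tfrac\delta2(m+1)\mathcal B_m\le\sum\mathcal B_i\mathcal B_j.$$
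Taking norms gives
$$\tfrac\delta2(yf)'\le h^2,\qquad\tfrac\delta2(yh)'\le bh,\qquad\tfrac\delta2(yb)'\le b^2.$$

If $b$ were bounded as $y\uparrow1$, the second inequality would bound $h$, and the first would then bound $f$. This contradicts (5.3), so $b(y)\to\infty$. The third inequality says that $-(1/(yb))'\le2/(\delta y^2)$. Integrating from $y$ to 1 gives
$$b(y)\ge\frac{\delta}{2(1-y)}.$$

Take $y=1-n^{-1/2}$. By Lemma 5.2, the terms of $b(y)$ with $m>n$ sum to at most $\sum_{m>n}m^{C_0}e^{-m/\sqrt n}=o(1)$. By (∗), the terms with $m\le n$ sum to at most $S(m_0)+Z_2(\mathcal U(n))^2$. Hence $Z_2(\mathcal U(n))^2\ge\delta\sqrt n/2-O(1)$. ∎

### 5.3 Lowering the cost of a connector

A **$(t,u,T)$-connector**, with $T$ an integer, is a law $w$ on paths of length between 1 and $T$ such that
$$w(\xi)\le e^uz^{|\xi|}\ \text{ for all }\xi,\qquad\|W\|\le e^{-t},$$
where $W(x,y)=w(\xi^-=x,\ \xi^+=y)$. Call a real number $\kappa$ **attainable** if there is a sequence of connectors with
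$$t\to\infty,\qquad T\ge t,\qquad\log^2T=o(t),\qquad u\le\kappa t+o(t).$$

*No negative number is attainable.* Indeed, summing $w$ gives $1\le e^uS(T)$, and $S(T)=e^{o(t)}$ by (5.1).

*Some number is attainable.* Take the loop-erasure of a $T$-step random walk conditioned not to end at its start. For large $T$ we have $\|W\|\le2\rho^T$, and $w(\xi)\le1\le\mu^Tz^{|\xi|}$. So we may take $u=T\log\mu$ and $t$ a small fixed multiple of $T$.

Given these two facts, the following proposition refutes (5.3).

**Proposition 5.4.** Assume (5.3), and put $\lambda=1/(2C_0+3)$. If $\kappa$ is attainable, then so is $\kappa-\lambda/5$.

*Proof.* We alternate connectors with the pieces supplied by Lemma 5.3. The pieces add entropy without increasing the norm. We must show that the chain can be made self-avoiding, and that the resulting path nearly determines its parts.

All limits are taken along a sequence witnessing $\kappa$. Along it, $T^{O(1)}$ and $S(2T)$ are $e^{o(t)}$.

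**Step 1: connector links.** Put $K=T^{20}$. Choose $r=O(\log T)$ with $V(r)\ge68rK^2$, and put $L=10r$. Given a path sampled from $w$, choose uniformly a $(K,L)$-open subpath whose ends lie within distance $2r$ of the respective original ends. One exists by Lemma 2.1. Let $w_1$ be its law and $W_1$ its endpoint kernel. Summing over the two discarded segments, and over the original endpoints, gives
$$w_1(\xi)\le e^uS(T)^2z^{|\xi|},\qquad\|W_1\|\le V(2r)^2e^{-t}.$$

Let $\mathcal K=\{\xi:\ w_1(\xi)\ge z^{|\xi|}/(2S(T))\}$. This set has $w_1$-probability at least $1/2$, and $z^m\mathcal K_m\le2S(T)W_1$ for each $m$. Let $w_2$ be $w_1$ conditioned on $\mathcal K$. Then
$$w_2(\xi)\le e^{\kappa t+o(t)}z^{|\xi|},\qquad Z_2(\mathcal K)\le e^{-t+o(t)}.\tag{5.4}$$

Call the tree links built from $w_2$ *connector links*. For the rest of the proof, $Q,I,O$ denote their kernels. For large $t$, these links have at most $2T$ vertices, their law is $2T^{-19}$-spread, and
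$$\|Q\|\le2V(L)^2\|W_1\|\le e^{-t+o(t)}.\tag{5.5}$$

**Step 2: piece links.** Choose $\ell=O(\log T)$ with $\rho^\ell\le T^{-20}$. Define usability using
$$J=P^\ell(I+O^{\mathsf T}),\qquad\theta=4T^{-19}\ge\|J\|.$$
Put $n=\lfloor e^{\lambda t}\rfloor$. For large $t$ we have $2(L+\ell)<T\le n$.

As with Kesten's irreducible bridges [K], we discard pieces that could be decomposed further. Let $\mathcal S$ be the set of paths of length at most $2T$, and put
$$\mathcal F=\mathcal S\,\mathcal E(n)\,\mathcal S,\qquad
\mathcal R=\bigcup_{j\ge1}\mathcal F(\mathcal K\mathcal F)^j,\qquad
\mathcal P=\mathcal U(n)\setminus\mathcal R.$$
Lemma 5.2 gives $Z_2(\mathcal F)\le e^{C_0\lambda t+o(t)}$. Since $2C_0\lambda<1$, it follows from (5.4) that $Z_2(\mathcal R)\to0$. By Lemma 5.3,
$$Z(\mathcal P)\ge Z_2(\mathcal P)\ge n^{1/5}.\tag{5.6}$$

Give each $\gamma\in\mathcal P$ the weight $z^{|\gamma|}/Z(\mathcal P)$. Call the $\ell$-step walk links built from this law *piece links*.

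**Step 3: the chain is clean.** Put $k=\lceil t^2\rceil\le T^2$. Form a chain of $2k$ links, alternately piece links and connector links. Each link has at most $3n$ vertices. We claim that each pair of links violates cleanness with probability $O(T^{-18})$.

Consider first a piece link $\alpha\gamma\beta$ followed by a connector link $\pi'=\alpha'\xi\beta'$. It suffices that $\gamma\cap\pi'$, $\alpha\cap\pi'$ and $\beta\cap\xi\beta'$ be empty. Re-root at $\gamma^-$, so that we sample $\gamma$, then its two walks, then $\pi'$. We obtain
$$\mathbb E\big[\#(\gamma\cap\pi')\mid\gamma\big]\le2\delta^{-2}(P^\ell I1_\gamma)(\gamma^+)\le4\delta^{-3}\theta,$$
$$\mathbb E\,\#(\alpha\cap\pi')\le2\delta^{-2}(\ell+1)\|P^\ell I\|\le2\delta^{-2}T\theta,$$
$$\mathbb E\,\#(\beta\cap\xi\beta')\le(\ell+1)\cdot2T^{-19}.$$
The first line uses the usability of $\gamma^+$. The second uses the independence of the two walks before conditioning. The third uses that connector links are spread. A connector link followed by a piece link is treated in the same way, with $O^{\mathsf T}$ and $\gamma^-$ in place of $I$ and $\gamma^+$.

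Next consider two connector links separated by a single piece link. By (3.1) and (5.2), they meet with probability at most $(2T)^2\cdot2\delta^{-2}T^{-40}$.

Every other pair is separated by at least one connector link. By (3.1) and (5.5), it meets with probability at most $(3n)^2\|Q\|\le e^{-t/3+o(t)}$.

This proves the claim. There are $O(T^4)$ pairs, so for large $t$ the chain is clean with probability at least $1/2$.

Let $w^*$ be the law of the path $\eta$ in (3.2), conditioned on cleanness. Its paths have length at most $T^*=6kn$. Since $\eta$ has the same endpoints as the chain, its endpoint kernel satisfies
$$\|W^*\|\le2\|Q\|^k\le e^{-kt+o(kt)}.\tag{5.7}$$

**Step 4: the weight of a path.** A *parsing* of $\eta$ is a factorization
$$\eta=\sigma_0\,\gamma_1\,\sigma_1\,\xi_1\,\sigma_2\,\gamma_2\cdots\gamma_k\,\sigma_{2k-1}\,\xi_k\,\sigma_{2k},$$
with *pieces* $\gamma_i\in\mathcal P$, *connectors* $\xi_i\in\mathcal K$, and $|\sigma_i|\le L+\ell$. Its *gaps* are the $k+1$ segments before, between and after the pieces. Each gap has length at most $2T$.

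A clean chain that produces $\eta$ also produces a parsing of $\eta$. By (5.4) and (5.6), the probability that the cores of the chain are those of a given parsing is at most
$$\prod_{i=1}^k\frac{z^{|\gamma_i|}}{Z(\mathcal P)}\,w_2(\xi_i)
\le z^{|\eta|}\,\mu^{(2k+1)(L+\ell)}\big(n^{-1/5}e^{\kappa t+o(t)}\big)^k.\tag{5.8}$$

We claim that *no piece of one parsing contains a connector of another parsing of the same path*.

Suppose that a piece $\gamma$ of the first parsing does. Delete from $\gamma$ the edges of all connectors of the second parsing that it contains. Each remaining segment, possibly a single vertex, contains no whole connector of the second parsing. It therefore meets at most one piece of the second parsing.

- If it meets none, it lies in a gap of the second parsing and belongs to $\mathcal S\subset\mathcal F$.
- If it meets the piece $\gamma'$, it consists of $\gamma\cap\gamma'$ with a member of $\mathcal S$ on each side. Each end of the subpath $\gamma\cap\gamma'$ is an end of $\gamma$ or of $\gamma'$, so it is exposed in $\gamma\cap\gamma'$. The segment again belongs to $\mathcal F$.

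Thus $\gamma\in\mathcal R$, contradicting $\gamma\in\mathcal P$. This proves the claim.

Fix one parsing of $\eta$. By the claim, every connector of any other parsing has an edge in a gap of the fixed one. Its starting time therefore has at most $3(k+1)T$ possible values. A parsing is determined by these $k$ starting times and the lengths of the $\xi_i$ and $\sigma_i$. So the number of parsings of $\eta$ is at most
$$(3(k+1)T)^k\,T^{3k+1}=e^{o(kt)}.$$
Combining this with (5.8), and the factor 2 from conditioning, gives
$$w^*(\eta)\le z^{|\eta|}\exp\big((\kappa-\lambda/5)\,kt+o(kt)\big).$$

Finally, $T^*\ge kt$ and $\log^2T^*=O(t^2)=o(kt)$. Together with (5.7), this shows that the laws $w^*$ witness the attainability of $\kappa-\lambda/5$. ∎

### 5.4 Proof of Theorem D

**Part 1.** Suppose that $G$ is unimodular. The constant $\lambda$ depends only on $G$. So under (5.3), finitely many applications of Proposition 5.4 would make a negative number attainable. Hence $\|\Omega_m\|<\mu^m$ for some $m$. Since $\Omega_{i+j}\le\Omega_i\Omega_j$ entrywise, the norms are submultiplicative, and part 1 follows.

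Suppose that $G$ is nonunimodular, with modular function $\Delta$. Hutchcroft [H1, Theorem 1.5] proved that
$$\lim_{n\to\infty}\Big(\sum_x\Omega_n(o,x)\Delta(o,x)^{1/2}\Big)^{1/n}<\mu.$$
By the Schur test with the function $\Delta(o,\cdot)^{1/2}$, the sum in parentheses bounds the norm of the symmetric kernel $\Omega_n$. This gives part 1.

**Parts 3–5.** The number of $n$-step paths from $o$ that end within distance $R$ of $o$ is at most $\|\Omega_n\|V(R)^{1/2}$. Since $c_n\ge\mu^n$, part 3 follows after decreasing $a$. Part 4 follows because $\Omega_m(x,y)\le\|\Omega_m\|$, and $\Omega_m(x,y)=0$ for $m<\operatorname{dist}(x,y)$. The number of polygons in part 5 is at most $d\|\Omega_{n-1}\|$.

**Part 2.** We use the standard bubble argument [MS], followed by the passage from susceptibility to counts used in [H1]. By part 1,
$$B=\sum_x\Big(\sum_n\Omega_n(o,x)z^n\Big)^2<\infty.$$
Put $\chi(y)=\sum_nc_n(zy)^n$ for $0<y<1$.

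Take a path $\omega$ from $o$ and a path $\omega'$ from $\omega^+$. Cut both at the first vertex $v$ of $\omega$ that lies on $\omega'$. This produces one path from $o$ with a marked vertex $v$, together with paths from $v$ to $\omega^+$ and back. Hence $\chi^2\le B\,(y\chi)'$. Integrating as in Lemma 5.3 gives $\chi(y)\le B/(1-y)$.

For $0\le i\le n$, submultiplicativity gives
$$2\sqrt{c_n(zy)^n}\le c_i(zy)^i+c_{n-i}(zy)^{n-i}.$$
Summing over $i$ yields $(n+1)\sqrt{c_n(zy)^n}\le\chi(y)$. Taking $y=n/(n+1)$ gives $c_n\le eB^2\mu^n$. ∎

This argument gives $c_n\le C\mu^n$ for every nonunimodular $G$, which also completes the proof of Theorem C.
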